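\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{a4wide,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\bp}{\mathbf p}
\newcommand{\sk}{\mathsf k}
\newcommand{\con}{\mathsf c}

\begin{document}

\title[Critical level-sets of the membrane model]{Continuity of the phase transition and mean-field behavior for level-set percolation of the membrane model in high dimensions}
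\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study level-set percolation for the Gaussian membrane model on $\bbZ^d$ at and near its critical level $h_\ast$. For all sufficiently large $d$ we prove that the level-set above $h_\ast$ has no infinite cluster, that the expected cluster size at level $h>h_\ast$ is of order $(h-h_\ast)^{-1}$, and that the critical cluster of the origin has at least $n$ vertices with probability of order $n^{-1/2}$. We also show that the density of the critical level-set is asymptotic to $1/(2d)$, which answers a question of Chiarini and Nitzschner on the growth of $h_\ast$ with the dimension. The proof uses no lace expansion. It is a bootstrap argument for chemical balls, built on \textit{decoupling inequalities without sprinkling}.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this article is the critical behavior of level-set percolation for the Gaussian membrane model. Chiarini and Nitzschner~\cite{CN} proved that this model has a phase transition at a finite level $h_\ast(d)$ for every $d\ge5$, and that $h_\ast(d)>0$ when $d$ is large. Muirhead~\cite{Mui}, using a decomposition of the field due to Schweiger~\cite{Sch}, then showed that the transition is sharp on the subcritical side, and bounded the percolation probability from below by a power of $h_\ast-h$. These results do not decide whether there is an infinite cluster at $h_\ast$. We prove that there is none when $d$ is large, compute two critical exponents, and locate $h_\ast$.

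For Bernoulli percolation in high dimensions such results go back to Hara and Slade~\cite{HS}, see~\cite{HM} for site percolation, and there are now approaches that avoid the lace expansion~\cite{BR,DMPS,DP}. A proof that critical Bernoulli percolation on $\bbZ^3$ has no infinite cluster was recently given in~\cite{OAI}. These works rely on independence. Among strongly correlated models, critical exponents are known for the Gaussian free field on cable graphs~\cite{DPR}, thanks to exact identities that have no known counterpart here. The membrane model has non-summable correlations in every dimension. It violates the van den Berg--Kesten (BK) inequality, and it lacks a maximum principle and a finite-volume FKG inequality.

\medskip

Let us fix the model and state our results. Under $\bbP$, let $\varphi=(\varphi_x)_{x\in\bbZ^d}$, $d\ge5$, be the centered Gaussian field with covariance $\bbE[\varphi_x\varphi_y]=G(x-y)$, where $G$ is the convolution square of the Green function of the simple random walk. Let $\cC$ be the cluster of the origin in $E^{\ge h}=\{x:\varphi_x\ge h\}$, and set
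\[
\theta(h)=\bbP[|\cC|=\infty],\qquad \chi(h)=\bbE[|\cC|],\qquad h_\ast=\inf\{h:\theta(h)=0\}.
\]
Our main result, Theorem~\ref{thm:main}, provides a dimension $d_0$ such that
\begin{equation}\label{eq:intro1}
\theta(h_\ast)=0\qquad\text{for all }d\ge d_0 .
\end{equation}
In these dimensions we show more precisely that, with constants depending on $d$ and for $\varepsilon\in(0,1]$ and $n\ge1$,
\begin{equation}\label{eq:intro2}
\chi(h_\ast+\varepsilon)\asymp\varepsilon^{-1},\qquad
\bbP_{h_\ast}[|\cC|\ge n]\asymp n^{-1/2},\qquad
\theta(h_\ast-\varepsilon)\le C\varepsilon ,
\end{equation}
where the subscript indicates the level. We also prove that $2d\,\bbP[\varphi_0\ge h_\ast]\to1$ at a polynomial rate, which gives
\begin{equation}\label{eq:intro3}
h_\ast(d)=\sqrt{2\log d}-\frac{\log(\pi\log d)+o(1)}{2\sqrt{2\log d}},\qquad d\to\infty .
\end{equation}
Finding the asymptotics of $h_\ast(d)$ is posed as an open problem at the end of~\cite[Section 6]{CN}. For the Gaussian free field, the leading term was obtained in~\cite{DR}. One expects~\eqref{eq:intro1} to hold for all $d\ge5$. We do not prove this, and the value of $d_0$ that our argument gives is very large.

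\medskip

We now outline the proof. Let $\chi_n$ be the expected volume of the ball of radius $n$ for the chemical distance. We assume that $\chi_n$ grows at most linearly, and deduce the same bound with a better constant. This type of bootstrap goes back to Slade~\cite{Sla}. The improvement comes from an inequality of the form $\chi_n^2\lesssim n\chi_{2n}$, which Kozma and Nachmias~\cite{KN} derived for Bernoulli percolation from the triangle condition. It requires that two clusters avoid each other with good probability, so we have to show that the endpoint of a long open path is spread out. There are three ingredients.

The first is a BK inequality, up to a constant factor, for sets whose mutual covariance is small. We prove it by Gaussian interpolation, in the spirit of~\cite{Pit,Mui2}. In contrast to the decoupling inequalities of~\cite{CN,Mui2}, it involves no change of level, so it can be used at $h_\ast$. The second is an elementary estimate, Lemma~\ref{lem:sym}: because independent symmetric vectors in high dimension are nearly orthogonal, convolution with a symmetric measure strongly reduces return probabilities. The third is an induction on scales, which controls the paths that come back close to themselves, for which the first ingredient does not apply.

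\medskip

The article has the following structure. Section~\ref{sec:not} contains notation and preliminary estimates, and Section~\ref{sec:dec} the decoupling inequalities. In Section~\ref{sec:spread} we prove that long paths are spread out. The bootstrap is carried out in Section~\ref{sec:boot}, and the main theorem is deduced in Section~\ref{sec:crit}.

Our convention on constants is as follows. In Sections~\ref{sec:not}--\ref{sec:boot}, the letters $c,C$ denote positive numerical constants whose value may change, and $c_0,c_1,\dots$ denote fixed numerical constants. None of them depends on $d$ or $h$, or on the parameters $r,K,m$ introduced below, unless a subscript says so. These parameters are fixed in this order, and $d$ is always taken large in terms of them. In Section~\ref{sec:crit}, constants may depend on $d$.

\section{Notation and useful results}\label{sec:not}

In this section we gather the facts about the covariance that we need, and write the level-set as an independent percolation in a random environment.

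We write $|x|$ for the $\ell^1$-norm, $B(x,n)$ for the corresponding ball, and $B(n)=B(0,n)$. Thus $|B(n)|\le\min\{(2d+1)^n,(2n+1)^d\}$. A \textit{path} of length $n$ is a self-avoiding nearest-neighbor sequence $\gamma=(\gamma_0,\dots,\gamma_n)$. We denote by $\gamma[i,j]$ its part between the times $i$ and $j$, and by $\gamma^\circ=\{\gamma_1,\dots,\gamma_{n-1}\}$ the set of its \textit{inner} vertices. A vertex is \textit{open} if it lies in $E^{\ge h}$, and a set or a path is open if all its vertices are. For $n\le\infty$, let $\cB_n(x)$ be the set of vertices joined to $x$ by an open path of length at most $n$, and put
\[
p=\bbP[\varphi_0\ge h],\qquad \tau_n(x)=\bbP[x\in\cB_n(0)],\qquad \chi_n=\sum_x\tau_n(x).
\]
We use $\|\cdot\|_{\ell^q}$ for functions on the lattice and $\|\cdot\|_q$ for random variables.

Let $D$ be the uniform distribution on the neighbors of the origin. Then $G=\sum_{n\ge0}(n+1)D^{*n}$ has Fourier transform $\widehat G=(1-\widehat D)^{-2}$. It satisfies $G\ge\delta_0$, it is invariant under signed permutations of the coordinates, and $G(0)=1+O(1/d)$ by~\cite[Lemma 2.1]{CN}. By pairing opposite steps one sees that
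\begin{equation}\label{eq:walks}
\text{at most $(2jd)^j$ walks of length $2j$ start and end at the origin.}
\end{equation}

\begin{lemma}
For $d\ge17$ we have $D^{*2j}(0)\le C(j+1)^{-6}$, and
\begin{equation}\label{eq:G}
\max_{x\ne0}G(x)\le C/d,\qquad \|G\|_{\ell^2}\le C,\qquad |\{x:G(x)\ge u\}|\le Cu^{-2}\quad(u>0).
\end{equation}
Moreover, for integers $k\ge1$, $d>16k$ and finite sets $S$,
\begin{equation}\label{eq:form}
\sum_{x,y\in S}G(x-y)\le|S|\big(1+C_k(|S|d^{-k})^{1/(2k)}\big).
\end{equation}
\end{lemma}

\begin{proof}
For $d'\le d$, the function $\widehat D$ is the average of its $d'$-dimensional versions over all choices of $d'$ coordinates. By Jensen's inequality, the mean of a convex function of $\widehat D$ over the torus is therefore at most its value in dimension $d'$. Taking $d'=12$ gives the first claim. Taking $d'=16k+1$ shows that the mean of $\widehat G^{4k}$ is at most $C_k$. Since $|\widehat G-1|\le3|\widehat D|\widehat G$, the Cauchy--Schwarz inequality and~\eqref{eq:walks} yield $(G-\delta_0)^{*2k}(0)\le C_kd^{-k}$. For $k=1$ this gives~\eqref{eq:G}, because each $x\ne0$ has at least $2d$ images under the symmetries. Finally, the $2k$-th power of the restriction of $G-\delta_0$ to $S$ has trace at most $C_k|S|d^{-k}$, which gives~\eqref{eq:form}.
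\end{proof}

We use the following result. It is a special case of~\cite[Theorem 1.2]{Mui}, which applies to the membrane model with exponent $\alpha=d-4$ by~\cite{Sch}.

\begin{theorem}[\cite{Mui,Sch}]\label{thm:Mui}
Let $d\ge11$. For $h>h_\ast$, the probability that $\cC$ has diameter at least $R$ decays stretched exponentially in $R$, so that $\chi(h)<\infty$. Moreover, $\theta(h_\ast-\varepsilon)\ge c_d\,\varepsilon^3$ for $\varepsilon\in(0,1]$.
\end{theorem}

The next lemma gives the starting point of the bootstrap.

\begin{lemma}\label{lem:start}
There is $c_0$ such that $h_0=c_0\sqrt{\log d}$ satisfies $\chi(h_0-1)\le d^{-2}$.
\end{lemma}

\begin{proof}
Let $h=h_0-1$. Write $\varphi=\sum_{j\ge0}D^{*j}*W$ with i.i.d.\ standard Gaussian variables $W_x$. Call the ball $B(x,j+1)$ \textit{high} if $(D^{*j}*W)(x)\ge h/(2(j+1)^2)$. This event depends only on $W$ in the ball. For large $c_0$, its probability is at most $\exp(-ch^2(j+1)^2)\le(2d+1)^{-20(j+1)}$.

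Every open vertex is the center of a high ball. Hence, if $x\in\cC$, there is a sequence of high balls such that the first contains $0$, the last contains $x$, and consecutive ones intersect. In a shortest such sequence, the balls with even index are disjoint, and so are those with odd index. By independence and the Cauchy--Schwarz inequality, each ball contributes the square root of its probability. Choosing its center and a point in it gives at most $(2d+1)^{2(j+1)}$ possibilities. Thus
\[
\chi(h)\le\sum_{k\ge1}\Big(\sum_{j\ge0}(2d+1)^{-8(j+1)}\Big)^k\le d^{-2}.\qedhere
\]
\end{proof}

Until the end of Section~\ref{sec:boot}, the level belongs to
\[
\cH=\{h\le h_0:\ 2dp\le2\}.
\]
For such levels, $p\ge d^{-C}$ and $h^2\ge(2-o(1))\log d$ as $d\to\infty$.

Since $\widehat G\ge\frac14$, we can write $\varphi=\eta+\frac12Z$, where $Z$ is i.i.d.\ standard Gaussian and $\eta$ is an independent Gaussian field with covariance $G-\frac14\delta_0$. This covariance lies between $0$ and $G$. By Pitt's theorem~\cite{Pitt}, increasing functions of a Gaussian vector with non-negative covariances are positively correlated. Under the conditional law $P^\eta$ given $\eta$, the vertices are open independently, with probabilities $p_x=\bbP[Z_x\ge2(h-\eta_x)\,|\,\eta]$. In particular the BK inequality~\cite{BK} holds under $P^\eta$. We write $\bp(S)=\prod_{x\in S}p_x$ and
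\[
\dot p_x=\partial p_x/\partial\eta_x\in(0,1),\qquad \Lambda_x=\dot p_x/p_x .
\]
The quantity $\Lambda_x$ is decreasing in $\eta_x$, and $\Lambda_x\le C(1+h+|\eta_x|)$. \textit{Replicas} are configurations built from the same $\eta$ and independent copies of $Z$.

Let $t_n(x,y)$ be the $P^\eta$-probability that there is a path from $x$ to $y$ of length at most $n$ whose inner vertices are open. Define $s_n(x,y)$ in the same way with length exactly $n$. These kernels are symmetric. We set
\[
a_n(x)=\sum_yt_n(x,y),\qquad \sigma_n(x)=\max_ys_n(x,y).
\]
By considering the inner part of a path, and by the BK inequality, we get
\begin{gather}
a_n(x)\le1+2d+2d\sum_{z\sim x}E^\eta[|\cB_n(z)|],\label{eq:aB}\\
P^\eta\big[\text{some path from $x$ to $y$ of length in $[k,n]$ has open inner vertices}\big]\le\sigma_k(x)\,a_n(y).\label{eq:long}
\end{gather}
The norm of a stationary field will mean the norm of its value at the origin. For a kernel $\sk$ we write $\sk f(x)=\sum_y\sk(x,y)f(y)$.

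\begin{lemma}\label{lem:schur}
Let $\sk\ge0$ be a symmetric random kernel and $f\ge0$ a random field, jointly stationary. Then $\|\sk f\|_q\le\|\sk1\|_{2q}\|f\|_{2q}$ for all $q\ge1$.
\end{lemma}

\begin{proof}
Let $a=\sk1$. By Jensen's inequality, $(\sk f)^q\le a^{q-1}\sk(f^q)$. We apply H\"older's inequality to the measure $\bbE\sum_y\sk(0,y)\,\cdot\,$, and use stationarity and symmetry. This gives
\[
\bbE[(\sk f)^q]\le\bbE[a^{2q}]^{\frac{q-1}{2q-1}}\,\bbE[af^{2q-1}]^{\frac q{2q-1}}\le\|a\|_{2q}^q\|f\|_{2q}^q.\qedhere
\]
\end{proof}

\section{Decoupling inequalities}\label{sec:dec}

The purpose of this section is to find substitutes for the BK inequality under $\bbP$. A \textit{site} is a vertex together with a replica, and we denote a site and its vertex by the same letter. The \textit{interaction} of two finite sets of sites is
\[
I(X,Y)=\sum_{x\in X,\,y\in Y}(1+|x|+|y|)\,G(x-y).
\]

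\begin{theorem}\label{thm:BK}
Let $\cP$ be a finite family of pairs $(X,Y)$ of disjoint finite sets of sites with $I(X,Y)\le\iota$. Then, with all quantifiers ranging over $(X,Y)\in\cP$,
\[
\bbP[\text{some }X\cup Y\text{ is open}]\le e^{C\iota\log d}\;\bbP[\text{some }X\text{ is open}]\;\bbP[\text{some }Y\text{ is open}].
\]
\end{theorem}

\begin{proof}
Given $\eta$, the probability on the left can only increase if the sets $Y$ are examined in a fresh family of replicas. To see this, switch the sites one at a time, as in~\cite{BK}, with everything else frozen. If the event depends on the current site, then before the switch it requires this site to be open. No pair uses the site twice, so after the switch the event holds as soon as a suitable one of the two copies is open.

Now let the two families of replicas have environments $\eta^1$ and $\eta^2$, distributed as $\eta$, with cross-covariance $s(G-\frac14\delta_0)$ for $s\in[0,1]$. Let $F(\eta^1,\eta^2)$ be the conditional probability of the event, and let $\Phi(s)=\bbE[F]$. The left-hand side of the claim is at most $\Phi(1)$, and $\Phi(0)$ is at most the product of the two probabilities on the right. Gaussian integration by parts gives
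\begin{equation}\label{eq:interp}
\Phi'(s)=\sum_{x,y}(G-\tfrac14\delta_0)(x-y)\,\bbE\Big[\frac{\partial^2F}{\partial\eta^1_x\,\partial\eta^2_y}\Big].
\end{equation}
The second difference of an increasing event in two sites is positive only if the event requires both of them to be open. The contribution of two sites $x,y$ to the second derivative is therefore at most $\Lambda^1_x\Lambda^2_y$ times the conditional probability that the event occurs and both sites are pivotal. Such sites belong to every open pair. Hence
\[
\Phi'(s)\le\iota\,\bbE[F\,\Theta],\qquad\text{where }\Theta=\max_{i,x}\frac{(\Lambda^i_x)^2}{1+|x|},
\]
the maximum being over the finitely many relevant vertices. A union bound gives $\bbE[\Theta]\le C\log d$. Since $F$ is increasing and $\Theta$ is decreasing, Pitt's theorem yields $\Phi'\le C\iota(\log d)\Phi$.
\end{proof}

Removing one vertex at a time and using~\eqref{eq:G}, we obtain in particular
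\begin{equation}\label{eq:small}
p^{|S|}\le\bbP[S\text{ is open}]\le2p^{|S|}\qquad\text{if $S$ has cardinality and diameter at most }d^{1/5},
\end{equation}
where the lower bound comes from Pitt's theorem.

We now introduce the bootstrap hypothesis. Let $M=\exp(\sqrt{\log d})$, which is larger than any power of $\log d$ and smaller than any power of $d$. The hypothesis reads
\begin{equation}\label{eq:B}\tag{B}
2d\,\chi_n\le Mn\qquad\text{for all }n\ge1 .
\end{equation}
Its first consequence is a crude bound on the moments of the volume.

\begin{proposition}\label{prop:vol}
Under~\eqref{eq:B}, $\big\||\cB_n(0)|\big\|_j\le(jnd)^C$ for all $j,n\ge1$. Consequently there is $c_1\geq 1$ such that
\begin{equation}\label{eq:vol}
\|a_n\|_n\le n^{c_1}\quad\text{and}\quad\bbP[a_n(0)>n^{c_1}]\le e^{-n}\qquad\text{for all }n\ge d^{1/5}.
\end{equation}
\end{proposition}

\begin{proof}
Let $V=|\cB_n(0)|$, so that $\bbE[V]\le n$. It suffices to show that
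\begin{equation}\label{eq:volrec}
\bbE[V^{j+1}]\le(jnd)^C(1+\bbE[V^j]),
\end{equation}
since~\eqref{eq:vol} then follows from~\eqref{eq:aB} and Markov's inequality.

Fix $x_1,\dots,x_j$. List all sets $X$ that are unions of $j$ paths of length at most $n$ from $0$ to $x_1,\dots,x_j$, and let $E_X$ be the event that $X$ is the first open set in the list. Put $u=C'jn\log d$ with a large constant $C'$, and $\delta=1/(j(n+1)^2u)$. Let $\cN(X)$ be the set of $y$ with $G(x-y)\ge\delta$ for some $x\in X$. By~\eqref{eq:G}, $|\cN(X)|\le(jnd)^C$. Let $A_{w,z}$ be the event that $w$ is joined to $z$ by an open path of length at most $n$ in $B(n)\setminus\cN(X)$. Considering last visits to $\cN(X)$, we get
\[
V\le|\cN(X)|+\sum_{w\text{ adjacent to }\cN(X)}\ \sum_z1_{A_{w,z}} .
\]

Let $f=P^\eta[E_X]$ and $g=P^\eta[A_{w,z}]$. Given that $X$ is open, $E_X$ is decreasing in the other vertices. Hence $P^\eta[E_X\cap A_{w,z}]\le fg$ by Harris' inequality. For the same reason $\partial f/\partial\eta_x$ equals $\Lambda_xf$ for $x\in X$, and is non-positive otherwise. The derivatives of $g$ are non-negative, vanish on $\cN(X)$, and sum to at most $(n+1)g\max_{B(n)}\Lambda$. Apply~\eqref{eq:interp} to $F=f(\eta^1)g(\eta^2)$, and let $\overline\Lambda$ be the maximum of $\Lambda^1$ and $\Lambda^2$ on $B(n)$. Then
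\[
\Phi'(s)\le u^{-1}\bbE[F\,\overline\Lambda{}^2]\le\Phi(s)+e^{-cu},
\]
so that $\bbP[E_X\cap A_{w,z}]\le e\,\bbP[E_X]\,\tau_n(z-w)+e^{1-cu}$. We sum over $z$, $w$, $X$ and $x_1,\dots,x_j$. There are at most $(2d+1)^{(j+2)n}$ terms, so the errors add up to at most $1$ if $C'$ is large. This proves~\eqref{eq:volrec}.
\end{proof}

We next decouple paths that start next to each other. These may interact strongly, and to control this we need to know that long paths are spread out. Let $K$ be a large parameter and $c_2=1/(40c_1+80)$. For integers $\ell\ge d^{1/5}$, consider the statement
\begin{equation}\label{eq:S}\tag{$\mathrm S_\ell$}
\bbP[\sigma_\ell(0)>\ell^{-K}]\le\exp(-\ell^{c_2}).
\end{equation}
As $\sigma_\ell\le1$, it implies $\|\sigma_\ell\|_4\le2\ell^{-K}$. We show in Section~\ref{sec:spread} that it follows from~\eqref{eq:B}.

Fix $q\le128$, vertices $o_1,\dots,o_q\in B(1)$, and $q$ replicas, not necessarily distinct. A \textit{system} is a tuple of paths $\gamma^1,\dots,\gamma^q$ starting at $o_1,\dots,o_q$, where $\gamma^i$ lives in the $i$-th replica and paths in the same replica are disjoint. It has a \textit{contact at time} $k\ge1$ if
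\[
G(\gamma^i_k-\gamma^j_l)\ge k^{-4}\qquad\text{for some $i,j$ and $l\le k$, with $l\le k/2$ if $i=j$.}
\]
Its \textit{scale} is the maximum of $L_0=\lfloor d^{1/4}\rfloor$ and the last time of contact. Note that for $L\ge L_0$, powers of $d$ can be absorbed into $L^C$.

A \textit{class} is a family $\cA$ of paths that is invariant under translations and under $x\mapsto-x$. We write $\tau_\cA(x)$ for the probability that some path in $\cA$ from $0$ to $x$ is open. The class $\cA^L$ consists of the paths obtained from those in $\cA$ by deleting at most $4L$ initial steps.

\begin{proposition}\label{prop:legs}
Assume~\eqref{eq:B}, and~\eqref{eq:S} for all $\ell\le n$. There are functions $\pi_L\ge0$ on $(\bbZ^d)^q$, with
\[
\|\pi_{L_0}\|_{\ell^1}\le d^C,\qquad\|\pi_L\|_{\ell^1}\le L^{C-K/2}\quad\text{for }L_0<L\le n,
\]
such that the following holds for all classes $\cA_1,\dots,\cA_q$ of paths of length at most $n$. The probability that there is an open system of scale $L$, in which $\gamma^i$ belongs to $\cA_i$ and ends at $x_i$, is at most
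\[
\sum_{w_1,\dots,w_q}\pi_L(w_1,\dots,w_q)\prod_{i=1}^q\tau_{\cA_i^L}(x_i-w_i).
\]
\end{proposition}

\begin{proof}
We split a system of scale $L$ into a core and at most $q$ legs. If $\gamma^i$ has length at most $2L$, we put it in the core and set $w_i=x_i$. Otherwise, let $l_i$ be the smallest time such that
\[
G(\gamma^i_{l_i}-\gamma^i_{k_i})\ge(2L)^{-4}\qquad\text{for some }k_i\in(2L,4L].
\]
Clearly $l_i\le2L+1$, and $l_i>L$ because there is no contact after time $L$. We put $\gamma^i[0,l_i-1]$ in the core, call the part of $\gamma^i$ from time $k_i$ on a \textit{leg}, and set $w_i=\gamma^i_{k_i}$. The core contains all vertices with times at most $L$.

Consider a vertex of a leg and a vertex of the core or of another leg, and let $k>2L$ be the larger of their times. We claim that their covariance is at most $16k^{-4}$. If they lie on the same path and $k\le4L$, this follows from the minimality of $l_i$. In all other cases it holds because there is no contact at time $k$. So the interaction of a leg with the core and the other legs is at most $C\sum_{k>2L}k^{2}k^{-4}\le Cd^{-1/4}$.

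For fixed $w_1,\dots,w_q$, we apply Theorem~\ref{thm:BK} to remove the legs one after the other. For paths without a leg we use $1\le\tau_{\cA^L_i}(0)/p$. This gives the stated bound, with $\pi_L(w)$ equal to $Cp^{-q}$ times the probability of the following event: there is an open system of paths of length at most $2L$, with a contact at time $L$ if $L>L_0$, whose endpoints are related to $w_1,\dots,w_q$ as above. By~\eqref{eq:G}, each endpoint leaves at most $L^C$ choices for $w_i$. Proposition~\ref{prop:vol} and the Cauchy--Schwarz inequality now give the bound on $\pi_{L_0}$, and for $L>L_0$
\[
\|\pi_L\|_{\ell^1}\le L^C\,\bbP[\text{some open system has a contact at time }L]^{1/2}.
\]

To bound this probability, let $\gamma^i_L$ and $\gamma^j_l$ form the contact, and put $\ell=\lceil L/2\rceil$. Split $\gamma^i$ at time $L-\ell$, and also at time $l$ if $i=j$. Given $\gamma^j_l$, there are at most $CL^8$ positions for $\gamma^i_L$. By the BK inequality, the $P^\eta$-probability is at most
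\[
CL^8\sum_{i,j}\big((t_L\sigma_\ell)(o_i)\,a_L(o_j)+(t_Lt_L\sigma_\ell)(o_i)\big).
\]
Its expectation is at most $L^{C-K}$, by Lemma~\ref{lem:schur}, \eqref{eq:vol} and~\eqref{eq:S}.
\end{proof}

For the two halves of a single path, the term of scale $L_0$ costs only a constant.

\begin{corollary}\label{cor:cut}
In the setting of Proposition~\ref{prop:legs}, let $L_0\le\overline L\le\infty$. For neighbors $y\sim y'$, consider the event that there are disjoint open paths, in $\cA_1$ from $y$ to $0$ and in $\cA_2$ from $y'$ to $x$, which after translation by $-y$ form a system of scale at most $\overline L$. The sum over $y\sim y'$ of the probabilities of these events is at most
\[
Cd\,\big(\tau_{\cA_1}*D*\tau_{\cA_2}\big)(x)+\big(\tau_{\cA_1^{\overline L}}*\Pi*\tau_{\cA_2^{\overline L}}\big)(x),
\]
for a function $\Pi\ge0$ with $\|\Pi\|_{\ell^1}\le1$.
\end{corollary}

\begin{proof}
If the scale is $L_0$, then by~\eqref{eq:G} the two disjoint paths have interaction at most $CL_0^3/d+C\sum_{k>L_0}k^{-2}\le Cd^{-1/4}$. Theorem~\ref{thm:BK} gives the first term. The other scales give the second term by Proposition~\ref{prop:legs}, since $2d\sum_{L>L_0}L^{C-K/2}\le1$ for large $K$.
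\end{proof}

\section{Spreading of long paths}\label{sec:spread}

This section is devoted to the following result. We assume~\eqref{eq:B} throughout.

\begin{theorem}\label{thm:spread}
For every sufficiently large $K$, if $d$ is large enough, then~\eqref{eq:S} holds for all $\ell\ge d^{1/5}$.
\end{theorem}

The proof is by induction on $\ell$. Let $c_3=3/c_2^2$. Lengths up to $d^{c_3}$ are handled by a direct computation, which starts from the following estimate. The product $\bp(S)^2$ is the $P^\eta$-probability that $S$ is open in two replicas. The sum of the two fields over $S$ has variance $4\sum_{x,y\in S}G(x-y)-|S|/2$. For $|S|\le d^{c_3}$ this is at most $(\frac72+o(1))|S|$, by~\eqref{eq:form}. The Gaussian tail bound then gives
\begin{equation}\label{eq:two}
\bbE[\bp(S)^2]\le d^{-(8/7-o(1))|S|}\le d^{-1.14|S|}\qquad\text{for }|S|\le d^{c_3}.
\end{equation}
For a path $\beta$, let $N(\beta)$ be the number of paths with the same length and endpoints. By~\eqref{eq:walks}, the sum of $N(\beta)$ over all paths of length $\rho$ from the origin is at most $(2\rho d)^\rho$.

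\begin{lemma}\label{lem:base}
Statement~\eqref{eq:S} holds for $d^{1/5}\le\ell\le d^{c_3}$.
\end{lemma}

\begin{proof}
Let $K'=(c_3+1)(2c_1+K)+1$, $\rho=\lceil100K'\rceil$ and $j=\lfloor(\ell-1)/\rho\rfloor$. For a path $\beta$, write $\beta^+$ for the set of its vertices other than the first. Call a path $\beta$ of length $\rho$ \textit{light} if $\bp(\beta^+)N(\beta)\le d^{-K'}$. The weights $\bp(\beta^+)$ of the light paths between two given vertices sum to at most $d^{-K'}$.

Split the first $j\rho$ steps of a path into $j$ blocks of length $\rho$. Distinguishing whether or not some block is light, we get
\[
s_\ell(0,x)\le a_\ell(0)\,d^{-K'}a_\ell(x)+H,
\]
where $H$ is the sum of $\bp(\gamma^+)$ over the paths $\gamma$ of length $j\rho$ from $0$ that have no light block. For such a path we may multiply $\bp(\gamma^+)$ by $d^{K'}\bp(\beta^+)N(\beta)>1$ for each block $\beta$. So~\eqref{eq:two} gives
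\[
\bbE[H]\le\big(d^{K'}(2\rho d)^\rho d^{-1.14\rho}\big)^j\le d^{-j\rho/8}\le e^{-\ell}.
\]
By~\eqref{eq:vol}, we have $a_\ell\le a_{\ell d}\le(\ell d)^{c_1}$ on all of $B(\ell)$, except with probability $(2d+1)^\ell e^{-\ell d}\le e^{-\ell}$. In that case the first term is at most $\ell^{-K}/2$. Markov's inequality for $H$ completes the proof.
\end{proof}

For longer paths, the spreading comes from the next lemma.

\begin{lemma}\label{lem:sym}
Let $\nu\ge0$ be a function on $\bbZ^d$ with finite total mass $A$, invariant under signed permutations of the coordinates. For every even $m\ge2$,
\[
\nu^{*(m+2)}(0)\le\nu(0)^{m+2}+\frac{(m+2)^4A^2}{d}\,\nu^{*m}(0).
\]
\end{lemma}

\begin{proof}
Call a pair of non-zero vectors $x,y$ \textit{aligned} if $|\langle x,y\rangle|\ge|x|_2|y|_2/(m+1)$, where $|\cdot|_2$ is the Euclidean norm. By symmetry, $\sum_{y\ne0}\nu(y)\langle x,y\rangle^2/|y|_2^2\le A|x|_2^2/d$. So the aligned pairs have $\nu\otimes\nu$-mass at most $(m+1)^2A^2/d$.

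Suppose that $x_1+\dots+x_{m+2}=0$ and that not all terms vanish. If $x_i$ is a longest term, then $\langle x_i,x_j\rangle\le-|x_i|_2^2/(m+1)$ for some $j$, so $x_i$ and $x_j$ are aligned. Given $i$, $j$, $x_i$ and $x_j$, the sum over the other terms is at most $\|\nu^{*m}\|_{\ell^\infty}$. This equals $\nu^{*m}(0)$ because $m$ is even.
\end{proof}

Fix an even integer $m\ge100(K+c_1)/c_2$. In the next two lemmas,
\begin{equation}\label{eq:ind}
k\ge d^{6/c_2}\text{ is an integer, and~\eqref{eq:S} is assumed for all }\ell\le k .
\end{equation}
We call two vertices $x,y$ \textit{close} if $G(x-y)\ge k^{-5}$. Every vertex is close to itself, and to at most $Ck^{10}$ vertices. A path is \textit{clean} if no two of its vertices whose times differ by at least $\sqrt k$ are close. Let $\overline n=\lceil k^{2/3}\rceil$, and let $\tau^\circ_j(x)$ be the probability that there is a clean open path from $0$ to $x$ with length in $[j,3\overline n]$.

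\begin{lemma}\label{lem:clean}
Under~\eqref{eq:ind}, we have $\|\tau^\circ_{\overline n}\|_{\ell^\infty}\le k^{-3m/5}$.
\end{lemma}

\begin{proof}
Put $T_n=2d\,\tau_n$ and $b(n)=T_n^{*m}(0)=\|T_n^{*m}\|_{\ell^\infty}$. We first show that
\begin{equation}\label{eq:b}
b(n)\le dn\qquad\text{for }2\le n\le k .
\end{equation}
Let $n'=\lfloor3n/2\rfloor$. A path with length in $(n,n']$ has at least $n/2$ edges whose removal leaves two paths of length at most $n$. Corollary~\ref{cor:cut} therefore gives
\[
T_{n'}\le T_n+\frac Cn\,T_n*\Pi'*T_n,\qquad\|\Pi'\|_{\ell^1}\le1 .
\]
We take the $m$-th convolution power, and use $\|T_n\|_{\ell^1}\le Mn$ to obtain
\[
b(n')\le b(n)+(CM)^mn^{-1}\|T_n^{*(m+1)}\|_{\ell^\infty}.
\]
Let $\overline b=\max\{b,d\}$. The Cauchy--Schwarz inequality, Lemma~\ref{lem:sym} and $T_n(0)\le2$ give
\[
\|T_n^{*(m+1)}\|_{\ell^\infty}^2\le b(n)\,T_n^{*(m+2)}(0)\le C_mM^2n^2\,\overline b(n)^2/d .
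\]
Since $M=d^{o(1)}$, it follows that $\overline b(n')\le(1+d^{-1/3})\overline b(n)$. Also $b(2)\le(2M)^m\le d$ and $n'\ge4n/3$. Iterating, and using that $b$ is increasing, we get~\eqref{eq:b}.

Now take a clean path with length in $[j,3\overline n]$, where $j\ge\overline n/2$, and remove one of its first $\lfloor\overline n/(4m)\rfloor$ edges. The two remaining paths form a system of scale at most $2\sqrt k$, because a later contact would contradict cleanness. After deleting up to $8\sqrt k$ further steps, the second path is still clean and has length at least $j-\overline n/(2m)$. Averaging over the removed edge, Corollary~\ref{cor:cut} gives
\[
\tau^\circ_j\le\frac{Cm}{\overline n}\,T_{3\overline n}*\Pi''*\tau^\circ_{j-\overline n/(2m)},\qquad\|\Pi''\|_{\ell^1}\le1 .
\]
We apply this $m-1$ times, starting from $j=\overline n$, and bound the last factor by $T_{3\overline n}$. Together with~\eqref{eq:b}, this yields
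\[
\|\tau^\circ_{\overline n}\|_{\ell^\infty}\le(Cm/\overline n)^{m-1}\cdot3d\overline n\le k^{-3m/5}.\qedhere
\]
\end{proof}

We now pass from clean paths to all paths, and from $\bbP$ to $P^\eta$.

\begin{lemma}\label{lem:mom}
Under~\eqref{eq:ind}, we have $\bbE[s_k(0,x)^d]\le k^{-md/2}$ for all $x$.
\end{lemma}

\begin{proof}
We may assume $x\in B(k)$. Let $\ell=\lceil k^{1/3}\rceil$, and let $\cG$ be the event that $a_k\le k^{c_1}$ and $\sigma_\ell\le\ell^{-K}$ on $B(k)$. Since $k^{c_2/3}\ge dk^{c_2/6}$, a union bound gives
\begin{equation}\label{eq:Gc}
|B(k)|^2\,\bbP[\cG^c]\le\tfrac12k^{-md}.
\end{equation}
The moment $\mu_j=\bbE[s_k(0,x)^j]$ is the probability that each of $j$ replicas contains a path of length $k$ from $0$ to $x$ with open inner vertices. We claim that
\begin{equation}\label{eq:murec}
\mu_{j+1}\le\tfrac12k^{-m/2}\mu_j+k^{-md}\qquad\text{for }0\le j<d,
\end{equation}
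which implies the lemma.

Choose such paths in the first $j$ replicas by a fixed rule. Let $X$ be their union, so that $|X|\le k^2$, and let $\gamma$ be such a path in the last replica. \textit{Mark} a time $i$ if $\gamma_i$ is close to a vertex of $X$, or to some $\gamma_l$ with $|i-l|\ge\sqrt k$. Put $J=2m$. We distinguish two cases.

\smallskip
\textit{Case 1: there are $2J+2$ marked times at mutual distance at least $\sqrt k$.} After reversing $\gamma$ if necessary, we can find times $0=b_0<b_1<\dots<b_J$ with gaps at least $\sqrt k$, such that for $i\ge1$ the vertex $\gamma_{b_i}$ is close to $X$ or to some $\gamma_{l_i}$ with $l_i\le b_i-\sqrt k$. Cut $\gamma[0,b_J]$ at all the times $l_i$, $b_i$ and $b_i-\lceil\sqrt k\rceil$. There are at most $k^{3J}$ choices for these times, and at most $3J$ pieces.

We condition on $\eta\in\cG$ and on the first $j$ replicas, apply the BK inequality to the pieces, and sum over the positions of the cut vertices in $B(k)$. For each $i$, the interval $[b_i-\lceil\sqrt k\rceil,b_i]$ contains a piece of length at least $\ell$. By~\eqref{eq:long} we can bound its factor by $k^{c_1-K/3}$, and we then delete it. What remains consists of $J+1$ stretches. The first starts at a fixed vertex. Each of the others contains a vertex $\gamma_{b_i}$, which is close to $X$ or to a cut vertex of an earlier stretch. So the remaining sum has the structure of a forest. Each piece contributes at most $k^{c_1}$ to it, and each closeness relation at most $Ck^{12}$. For large $K$, the conditional probability of Case 1 is therefore at most
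\[
C_J\big(k^{3}\cdot k^{3c_1}\cdot k^{12}\cdot k^{c_1-K/3}\big)^J\le k^{-m}.
\]
This case contributes at most $k^{-m}\mu_j+\bbP[\cG^c]$.

\smallskip
\textit{Case 2: there are no such times.} Then the marked times are covered by $2J+1$ intervals of length $2\sqrt k$. So there is an interval $[i_1,i_2]\subset(0,k)$ of length $2\overline n$ without marked times. Let $i$ be the first time and $i'$ the last time at which $\gamma$ is close to a vertex of $\gamma[i_1,i_2]$, and let $\gamma_l$ and $\gamma_{l'}$ be the respective vertices. As $l$ and $l'$ are unmarked, we have $l<i_1+\sqrt k$ and $l'>i_2-\sqrt k$.

The path $\gamma[l,l']$ is open and clean, and its length lies in $[\overline n,2\overline n]$. None of its vertices is close to $X$ or to an inner vertex of $\gamma[0,i]$ or $\gamma[i',k]$. Its interaction with all these sites is thus at most $k^2\cdot k\cdot3k\cdot k^{-5}=3/k$. We fix the positions of $\gamma_i,\gamma_l,\gamma_{l'},\gamma_{i'}$, separate $\gamma[l,l']$ from the rest by Theorem~\ref{thm:BK}, and sum over these positions. This case then contributes at most
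\[
Ck^{20}\,\|\tau^\circ_{\overline n}\|_{\ell^\infty}\,\bbE\big[s_k(0,x)^ja_k(0)a_k(x)\big]\le Ck^{20-3m/5}\big(k^{2c_1}\mu_j+|B(k)|^2\bbP[\cG^c]\big),
\]
by Lemma~\ref{lem:clean}. Adding the two contributions and using~\eqref{eq:Gc} gives~\eqref{eq:murec}.
\end{proof}

The last step upgrades this moment bound to a stretched exponential tail, by Gaussian isoperimetry.

\begin{proof}[Proof of Theorem~\ref{thm:spread}]
By Lemma~\ref{lem:base}, we may assume that $\ell>d^{c_3}$ and that the statement holds for all smaller lengths. Then $k=\lceil\ell^{2c_2}\rceil$ satisfies~\eqref{eq:ind}. Let $\cG'$ be the set of environments on $B(2\ell)$ for which
\[
a_k\le k^{c_1},\qquad a_\ell\le\ell^{c_1},\qquad\sigma_k\le k^{-m/4}\qquad\text{on }B(\ell).
\]
By~\eqref{eq:vol} and Lemma~\ref{lem:mom}, its complement has probability at most
\[
2(2\ell+1)^de^{-k}+(4\ell+1)^{2d}k^{-md/4}\le\tfrac12 .
\]
Let $\Sigma$ be the covariance matrix of $\eta$ on $B(2\ell)$. By the Gaussian isoperimetric inequality~\cite{Bor}, with probability at least $1-e^{-k/2}\ge1-\exp(-\ell^{c_2})$ we can write
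\[
\eta=\eta'+g,\qquad\eta'\in\cG',\qquad g=\Sigma^{1/2}f,\qquad\|f\|_{\ell^2}\le\sqrt k .
\]
It remains to show that $\sigma_\ell(0)\le\ell^{-K}$ for every such $\eta$.

By Young's inequality and~\eqref{eq:G}, $\Sigma$ maps $\ell^{4/3}$ to $\ell^4$ with norm at most $C$. Hence $\|g\|_{\ell^4}\le C\sqrt k$. The set $W=\{|g|>k^{-c_1-1}\}$ therefore has at most $Ck^{4c_1+6}\le\ell^{1/4}$ elements. Let $v=|g|1_{B(\ell)\setminus W}$, and let primes refer to $\eta'$. By~\eqref{eq:long}, for $z,y\in B(\ell)$,
\begin{equation}\label{eq:primelong}
P^{\eta'}\big[\text{some path from $z$ to $y$ of length in $[k,\ell]$ has open inner vertices}\big]\le\ell^{c_1}k^{-m/4}.
\end{equation}
Treating paths of length at most $k$ separately, and using H\"older's inequality for the others, we get for $z\in B(\ell)$
\begin{equation}\label{eq:kato}
\sum_yt'_\ell(z,y)v(y)\le k^{c_1}k^{-c_1-1}+\ell^{c_1}k^{-m/16}\|v\|_{\ell^4}\le\tfrac12 .
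\end{equation}

Couple $P^\eta$ and $P^{\eta'}$ using one uniform variable per vertex. Call a vertex \textit{new} if it is open for $\eta$ and closed for $\eta'$. For $y\in B(\ell)\setminus W$ this has probability at most $v(y)$. Fix $z,z'\in B(\ell)$, and consider paths from $z$ to $z'$ in $B(\ell)$ with length in $[\sqrt\ell,\ell]$, whose inner vertices avoid $W$ and are open for $\eta$. If such a path has $j$ new inner vertices, they cut it into $j+1$ pieces, to which we apply the BK inequality under $P^{\eta'}$. If $j<k$, one piece has length at least $\sqrt\ell/k\ge k$, and we bound it by~\eqref{eq:primelong}. If $j\ge k$, we bound the last piece by $1$. In both cases we sum over the new vertices by~\eqref{eq:kato}, working from the two ends of the path. The probability that such a path exists is thus at most
\[
\sum_{j<k}(j+1)2^{-j}\ell^{c_1}k^{-m/4}+\sum_{j\ge k}2^{-j}\le5\ell^{c_1}k^{-m/4}.
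\]
Every path of length $\ell$ from $0$ to $x$ contains a piece of length at least $\sqrt\ell$ with endpoints in $W\cup\{0,x\}$ and no inner vertex in $W$. Hence
\[
\sigma_\ell(0)\le5(\ell^{1/4}+2)^2\ell^{c_1}k^{-m/4}\le\ell^{-K},
\]
by the choice of $m$.
\end{proof}

\section{The bootstrap}\label{sec:boot}

We now show that hypothesis~\eqref{eq:B} improves itself, and hence holds down to the critical level.

\begin{theorem}\label{thm:boot}
For $d$ large enough, $h_\ast\in\cH$, hypothesis~\eqref{eq:B} holds for all $h\in[h_\ast,h_0]$, and $2d\,\bbP[\varphi_0\ge h_\ast]\le1+d^{-1/11}$.
\end{theorem}

By Theorem~\ref{thm:spread}, Proposition~\ref{prop:legs} and Corollary~\ref{cor:cut} are available for all $n$ whenever~\eqref{eq:B} holds. We record two consequences.

\begin{lemma}\label{lem:cons}
Assume~\eqref{eq:B}. Then
\begin{equation}\label{eq:amom}
\|a_n\|_{128}\le d^C\chi_n\qquad\text{for }1\le n\le\infty .
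\end{equation}
Moreover,
\begin{equation}\label{eq:sub}
\chi\le\frac{4p}{1-2dp}\qquad\text{if }2dp\le1-d^{-1/11}.
\end{equation}
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:legs} to $128$ distinct replicas with $o_i=0$, and sum over the endpoints and the scale. This gives $\|E^\eta[|\cB_n(0)|]\|_{128}\le d^C\chi_n$ for finite $n$. Now~\eqref{eq:amom} follows from~\eqref{eq:aB}, the bound $\chi_n\ge p\ge d^{-C}$, and monotone convergence.

For~\eqref{eq:sub}, let $k=\lceil d^{1/10}\rceil$. By~\eqref{eq:small}, the expected number of open paths of length $j\le k$ from the origin is at most $2p(2dp)^j$. So $\chi_k\le2p/(1-2dp)\le d^{-1/2}$. Remove from each longer path the edge between the times $k$ and $k+1$. For $n>k$, Corollary~\ref{cor:cut} gives
\[
\chi_n\le\chi_k+\big(C(2dp)^{k+1}+\chi_k\big)\chi_n\le\chi_k+\tfrac12\chi_n .\qedhere
\]
\end{proof}

The next lemma says that two clusters at the ends of a short path often avoid each other. Let $r\ge100$ be an integer. For a path $\gamma$ of length $r$, define
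\[
F^n_\gamma(x,y)=\{x\in\cB_n(\gamma_0),\ y\in\cB_n(\gamma_r),\ \gamma_r\notin\cB_\infty(\gamma_0)\}.
\]
Let $\cX_\gamma$ be the event that some vertex of $\gamma$ has at least $\log d$ open neighbors.

\begin{lemma}\label{lem:sep}
One can fix $r$, and then $K$, such that the following holds. If~\eqref{eq:B} holds at a level $h>h_\ast$ with $2dp\ge\frac12$, then for $1\le n\le\infty$,
\[
\sum_{\gamma:\,\gamma_0=0}\ \sum_{x,y}\bbE\big[\bp(\gamma^\circ)\,P^\eta[F^n_\gamma(x,y)\setminus\cX_\gamma]\big]\ge4^{-r}d\,\chi_n^2 .
\]
\end{lemma}

\begin{proof}
We follow Aizenman and Newman~\cite{AN} under $P^\eta$. Write $b=\gamma_r$ and $t=t_\infty$, and let $\overline\cC$ consist of $\cC$ and its neighbors. Given $\cC$, the vertices outside $\overline\cC$ keep their law. The probability of an open path of length at most $n$ from $b$ to $y$ that avoids $\overline\cC$ is therefore at least
\[
P^\eta[y\in\cB_n(b)]-\sum_{z\in\overline\cC}t(b,z)t_n(z,y).
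\]
The BK inequality also gives $P^\eta[x\in\cB_n(0),z\in\overline\cC]\le\sum_ut(0,u)t_n(u,x)t(u,z)$. Hence
\begin{equation}\label{eq:AN}
\sum_{x,y}P^\eta[F^n_\gamma(x,y)]\ge E^\eta[|\cB_n(0)|]\,E^\eta[|\cB_n(b)|]-\sum_{u,z}t(0,u)t(u,z)t(z,b)\,a_n(u)a_n(z).
\end{equation}
We multiply by $\bp(\gamma^\circ)$, sum over $\gamma$ and take expectations. There are at least $d^r$ paths, so by Pitt's theorem the first term contributes at least $d^rp^{r-1}\chi_n^2\ge4^{1-r}d\chi_n^2$. It suffices to show that the second term and the event $\cX_\gamma$ each contribute at most $\chi_n^2$.

Let $\con(x,y)$ be the sum of $\bp(\gamma^\circ)$ over the paths of length $r$ from $x$ to $y$. Then $\con1\le(2d)^r$. By the Cauchy--Schwarz inequality and~\eqref{eq:two},
\[
\bbE\Big[\sum_y\con(0,y)^2\Big]\le(2rd)^rd^{-1.14(r-1)}\le d^{-r/8},\qquad\text{so}\qquad\big\|\max_y\con(0,y)\big\|_2\le d^{-r/16}.
\]
The second term in~\eqref{eq:AN} contributes the expectation of a cycle of four symmetric kernels $t,t,t,\con$, with weights $a_n$ at two of its vertices. By stationarity we may root such a cycle at the start of any one of its kernels, and bound that kernel by its row maximum. The rest is a chain of the form $f_0\,\sk_1(f_1\,\sk_2(f_2\,\sk_3f_3))$, where two of the $f_i$ equal $a_n$ and the others equal $1$. By H\"older's inequality and Lemma~\ref{lem:schur}, its $L^2$-norm is at most $\|a_n\|_{128}^2\prod_i\|\sk_i1\|_{128}$.

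Since $t_L-t_{L-1}\le s_L$, the product of the three kernels $t$ is bounded by the product of three kernels $t_{L_0}$ plus, for each $L>L_0$, three products in which one factor is $s_L$ and the other two are $t_L$. In the first product we take the row maximum of $\con$, and in the others that of $s_L$. By~\eqref{eq:vol}, \eqref{eq:amom} and~\eqref{eq:S}, the total is at most
\[
d^C\Big(d^{-r/16}+(2d)^r\sum_{L>L_0}L^{C-K}\Big)\chi_n^2 .
\]
This is at most $\chi_n^2$ if we choose first $r$ and then $K$ large enough.

Finally, $\cX_\gamma$ depends only on $B(r+1)$. On $F^n_\gamma(x,y)$ there are disjoint open paths from this ball to $x$ and to $y$. Keeping their parts after the last visit to the ball, we get
\[
\sum_{x,y}P^\eta[F^n_\gamma(x,y)\cap\cX_\gamma]\le P^\eta[\cX_\gamma]\Big(\sum_{z\in B(r+1)}a_n(z)\Big)^2 .
\]
By~\eqref{eq:small}, $\bbP[\cX_\gamma]\le2(r+1)2^j/j!$ with $j=\lceil\log d\rceil$, which is smaller than any power of $d$. By~\eqref{eq:amom}, the total contribution is at most $d^{Cr}\chi_n^2\max_\gamma\bbP[\cX_\gamma]^{1/2}\le\chi_n^2$.
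\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boot}]
Let $f(h)=\sup_{n\ge1}2d\chi_n/n$. We first show that
\begin{equation}\label{eq:improve}
\text{if }h\in\cH,\ h>h_\ast\text{ and }f(h)\le M,\qquad\text{then }f(h)\le M/2 .
\end{equation}
If $2dp\le\frac12$, this follows from~\eqref{eq:sub}. Otherwise fix $n<\infty$. Let $F'_\gamma(x,y)$ be the set of configurations obtained from those in $F^n_\gamma(x,y)\setminus\cX_\gamma$ by opening $\gamma^\circ$. By independence,
\[
\bp(\gamma^\circ)\,P^\eta[F^n_\gamma(x,y)\setminus\cX_\gamma]\le P^\eta[F'_\gamma(x,y)].
\]
On $F'_\gamma(x,y)$ we have $y\in\cB_{2n+r}(x)$, and every open path from $x$ to $y$ meets $\gamma$. Moreover, $\gamma$ is open and each of its vertices has at most $\log d+r$ open neighbors. So for given $x,y$, a configuration lies in $F'_\gamma(x,y)$ for at most $(2n+r+1)(r+1)(\log d+r)^r$ paths $\gamma$. Lemma~\ref{lem:sep} and translation invariance now give
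\[
(2d\chi_n)^2\le C_rn(\log d)^r\cdot2d\chi_{2n+r}\le C_r(\log d)^rMn^2\le(Mn/2)^2,
\]
which proves~\eqref{eq:improve}.

By Lemma~\ref{lem:start}, $h_\ast\le h_0-1$ and $f(h_0)\le1$. Each $\chi_n$ is continuous in $h$, and $\chi<\infty$ above $h_\ast$ by Theorem~\ref{thm:Mui}. Hence $f$ is continuous on $(h_\ast,\infty)$. Let $h_1$ be the level at which $2dp=2$. By~\eqref{eq:improve}, hypothesis~\eqref{eq:B} holds on $(\max\{h_\ast,h_1\},h_0]$. It then also holds at the left endpoint, by continuity of each $\chi_n$.

It remains to show that~\eqref{eq:B} forces $2dp\le1+d^{-1/11}$, which also gives $h_\ast>h_1$. Let $k=\lceil d^{1/10}\rceil$, and consider the paths of length $k$ from the origin whose steps use $k$ distinct coordinates. There are at least $(2d)^k/2$ of them, and $k!$ for each endpoint. Given one such path, at most $k^{2j}$ others with the same endpoint have exactly $j$ vertices outside it. By~\eqref{eq:small} and inclusion--exclusion, a given endpoint is reached by an open one with probability at least
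\[
k!\,p^{k+1}\Big(1-2\sum_{j\ge1}(k^2p)^j\Big)\ge\tfrac12k!\,p^{k+1}.
\]
Therefore $(2dp)^{k+1}\le8d\chi_k\le4Mk$, and the claim follows.
\end{proof}

\section{Critical behavior}\label{sec:crit}

In this last section we prove the results announced in the introduction.

\begin{theorem}\label{thm:main}
There is $d_0$ such that for every $d\ge d_0$ the following hold, with constants $c,C\in(0,\infty)$ depending on $d$.
\begin{itemize}
\item[(i)] (Continuity) $\theta(h_\ast)=0$, and $\theta(h_\ast-\varepsilon)\le C\varepsilon$ for all $\varepsilon>0$.
\item[(ii)] (Susceptibility) $c\varepsilon^{-1}\le\chi(h_\ast+\varepsilon)\le C\varepsilon^{-1}$ for $\varepsilon\in(0,1]$.
\item[(iii)] (Critical volume) $cn^{-1/2}\le\bbP_{h_\ast}[|\cC|\ge n]\le Cn^{-1/2}$ for $n\ge1$.
\item[(iv)] (Critical level) $\big|2d\,\bbP[\varphi_0\ge h_\ast]-1\big|\le d^{-1/11}$. In particular, \eqref{eq:intro3} holds.
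\end{itemize}
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:boot}, Lemma~\ref{lem:cons} applies at all levels in $[h_\ast,h_0]$. At these levels, the tree-graph inequality~\cite{AN} under $P^\eta$ and stationarity give
\begin{equation}\label{eq:second}
\bbE[|\cC|^2]\le\bbE\Big[\sum_ut_\infty(0,u)a_\infty(u)^2\Big]=\bbE[a_\infty(0)^3]\le C\chi^3 .
\end{equation}

We compare different levels by the method of~\cite{DM,Hut}. Given $\eta$, explore $\cC$ by revealing the variables $Z_x$ one at a time, until the cluster is exhausted or $n$ open vertices are found. This takes $N\le1+2d\min\{|\cC|,n\}$ steps. Passing from level $h$ to level $h'<h$ amounts to shifting each revealed variable by $\lambda=2(h-h')$. The relative entropy of the exploration at level $h$ with respect to that at level $h'$ is thus $\lambda^2\bbE_h[N]/2$. It dominates the squared Hellinger distance, so
\begin{equation}\label{eq:entropy}
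\bbP_{h'}[|\cC|\ge n]\le2\chi(h)/n+C(h-h')^2(1+\chi(h)).
\end{equation}
The eighth moment of the likelihood ratio is at most $\exp(C\lambda^2n)$. By H\"older's inequality, we also have
\begin{equation}\label{eq:holder}
\bbP_{h'}[|\cC|\ge n]\le C\,\bbP_h[|\cC|\ge n]^{7/8}\qquad\text{if }n\le(h-h')^{-2}.
\end{equation}

We claim that $\chi(h_\ast)=\infty$. Otherwise, \eqref{eq:second} gives $\bbP_{h_\ast}[|\cC|\ge n]\le Cn^{-2}$. Then~\eqref{eq:holder} gives $\theta(h_\ast-\varepsilon)\le C\varepsilon^{7/2}$, which contradicts Theorem~\ref{thm:Mui}. In view of~\eqref{eq:sub}, it follows that $2d\,\bbP[\varphi_0\ge h_\ast]>1-d^{-1/11}$. Together with Theorem~\ref{thm:boot}, this proves the estimate in (iv). The expansion~\eqref{eq:intro3} follows from $G(0)=1+O(1/d)$ and the asymptotics of the Gaussian tail.

We turn to (ii). Russo's formula and the BK inequality under $P^\eta$, together with~\eqref{eq:amom}, give
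\[
-\frac{d\chi_n}{dh}\le\bbE\Big[\sum_vt_n(0,v)a_n(v)\Big]=\bbE[a_n(0)^2]\le C\chi_n^2\qquad\text{on }[h_\ast,h_0].
\]
Thus $1/\chi_n(h_\ast+\varepsilon)\le1/\chi_n(h_\ast)+C\varepsilon$. Letting $n\to\infty$ proves the lower bound.

For the upper bound, let $h>h_\ast$ be so close to $h_\ast$ that $2dp\ge\frac12$. Lemma~\ref{lem:sep} with $n=\infty$ shows that $\sum_{\gamma:\gamma_0=0}\sum_{x,y}\bbP[F^\infty_\gamma(x,y)]\ge\chi^2$. We have $\sum_{x,y}P^\eta[F^\infty_\gamma(x,y)]\le a_\infty(0)a_\infty(\gamma_r)$. So by~\eqref{eq:amom} there is $u=u(d)$ such that the environments with $|\eta|\le u$ on $B(r)$ contribute at least $\chi^2/2$. For these environments, $p_v$ and $\dot p_v$ are bounded below on $B(r)$. If $F^\infty_\gamma(x,y)$ occurs and we open the inner vertices of $\gamma$ one at a time, then at some step the next vertex is pivotal for the event $\{x\leftrightarrow y\}$ that $x$ and $y$ are connected. Therefore
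\[
P^\eta[F^\infty_\gamma(x,y)]\le C\sum_{v\in\gamma^\circ}\dot p_v\,P^\eta[v\text{ is pivotal for }x\leftrightarrow y].
\]
We sum over $x,y,\gamma$, and use translation invariance and Russo's inequality. This gives $-\chi'(h)\ge c\chi(h)^2$ wherever the derivative exists. Since $1/\chi$ is increasing, integration yields $1/\chi(h_\ast+\varepsilon)\ge c\varepsilon$ for small $\varepsilon$, and hence for all $\varepsilon\le1$ by monotonicity.

Now apply~\eqref{eq:entropy} with $h=h_\ast+\varepsilon$ and $h'=h_\ast-\varepsilon$, and let $n\to\infty$. This gives $\theta(h_\ast)\le\theta(h_\ast-\varepsilon)\le C\varepsilon$, which is (i). Taking instead $h=h_\ast+n^{-1/2}$ and $h'=h_\ast$ gives the upper bound in (iii).

For the lower bound in (iii), let $h=h_\ast+\varepsilon$ with $\varepsilon\le1$. By the upper bound in (iii) and monotonicity, $\bbE_h[|\cC|;|\cC|<\delta\varepsilon^{-2}]\le C\sqrt\delta/\varepsilon$. By (ii), this is at most $\chi(h)/2$ for a small constant $\delta$. The Cauchy--Schwarz inequality and~\eqref{eq:second} then give
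\[
\bbP_{h_\ast}[|\cC|\ge\delta\varepsilon^{-2}]\ge\bbP_h[|\cC|\ge\delta\varepsilon^{-2}]\ge\frac{\chi(h)^2}{4\bbE_h[|\cC|^2]}\ge c\varepsilon .
\]
The choice $\varepsilon=\sqrt{\delta/n}$ completes the proof.
\end{proof}

\begin{remark}
1) The triangle condition also holds at $h_\ast$ for $d\ge d_0$. Indeed, by Theorem~\ref{thm:spread} and~\eqref{eq:B},
\[
\tau_\infty^{*3}(0)\le\tau_{L_0}^{*3}(0)+3\sum_{L>L_0}\bbE[\sigma_L(0)]\chi_L^2<\infty .
\]

2) We have not proved the matching lower bound $\theta(h_\ast-\varepsilon)\ge c\varepsilon$. The best lower bound we know is that of~\cite{Mui}, which holds with any exponent larger than $2(d-1)/(d-4)$.

\smallskip
3) Whether $\theta(h_\ast)=0$ for $5\le d<d_0$ remains open. The heuristic criterion of~\cite{Wei} suggests that the exponents in Theorem~\ref{thm:main} are correct for $d>8$, and that the correlations change the critical behavior in lower dimensions.
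\end{remark}

\end{document}
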